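\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\CN}{\mathcal N}
\newcommand{\CF}{\mathcal F}
\newcommand{\CB}{\mathcal B}
\newcommand{\EE}{\mathbb E}
\newcommand{\br}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Eigenfunctions of Casimir operators]{Quantum unique ergodicity inside an automorphic representation}
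\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=\Gamma\backslash G$ be a compact irreducible quotient of a semisimple Lie group without compact factors. We prove that for every orthonormal sequence $\phi_n$ in an irreducible subrepresentation of $L^2(X)$, the measures $|\phi_n|^2dx$ converge to the invariant measure. No arithmeticity, temperedness or regularity is assumed, and no averaging is needed. As a consequence, joint eigenfunctions of the Casimir operators are observable from every open set.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Equidistribution problem}
Let $X$ be a compact manifold, and let $V\subset L^2(X)$ be a joint eigenspace of some commuting differential operators. If the system is not elliptic, $V$ may be infinite-dimensional. How is the mass $|\phi|^2dx$ distributed when a unit vector $\phi\in V$ tends weakly to zero?

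Local theory says that a limit measure is the projection of a measure invariant under the characteristic flow. In general nothing more is true. For the wave operator on the square two-torus, $V$ contains all functions of $x-y$, and the mass can concentrate on one closed light ray.

We study the question for $X=\Gamma\backslash G$ with $G$ semisimple, and for the centre of the enveloping algebra. Then $V$ is a finite sum of automorphic representations. For $G=\operatorname{PSL}_2(\br)$ the characteristic flow is the horocycle flow, which is uniquely ergodic. In this case Reznikov \cite{R} proved effective equidistribution for the $K$-types of a fixed representation; see also Zelditch \cite{Z} and Charles--Lefeuvre \cite{CL}.

In higher rank the closest result is due to Nelson and Venkatesh \cite[\S\S26--27]{NV}. For a tempered representation on a compact arithmetic quotient, they average $|\phi|^2$ over the vectors microlocalized in a region of the rescaled coadjoint orbit. They obtain limit measures attached to \emph{regular} nilpotent elements, and show by Ratner's theorem that these are equidistributed.

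This leaves open the question for individual vectors, which may be microlocalized near any nilpotent orbit. It also leaves out the representations that see no regular nilpotent element, for example all representations of a group which is not quasi-split. We answer the question for all vectors in all representations.

\subsection{Casimir operators}

\subsubsection{The space}
Let $G$ be a connected semisimple Lie group of dimension $d$, with finite centre and without compact factors. Let $\Gamma\subset G$ be an irreducible cocompact lattice, and let $dx$ be the invariant probability measure on $X=\Gamma\backslash G$. We write $R(g)\phi(x)=\phi(xg)$. The Lie algebra $\fg$ acts on $X$ by vector fields.

We denote the Killing form by $\la\cdot,\cdot\ra$ and the scalar product of $L^2(X)$ by $(\cdot,\cdot)$. Fix a Cartan involution $\vartheta$ with maximal compact subgroup $K$. Put $|Y|^2=-\la Y,\vartheta Y\ra$, and let $Y_1,\dots,Y_d$ be an orthonormal basis of $\fg$.

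\subsubsection{Eigenvalues and frequency}
Let $P_1,\dots,P_r$ be homogeneous generators of $S(\fg)^G$, of positive degrees $d_j$. We view them as polynomials on $\fg$ and take $P_1$ to be the Killing form. Their common zero set is the nilpotent cone $\CN$. Their symmetrizations $C_j$ are the Casimir operators. For $\Lambda\ge1$, let $V_\Lambda$ be the closed span of the irreducible subrepresentations of $L^2(X)$ on which $|C_j|\le\Lambda^{d_j}$ for all $j$.

The elliptic operator $\Delta=-\sum Y_j^2$ commutes with the projection to $V_\Lambda$. We say that $\phi$ has \emph{frequency at least $T$} if it lies in the spectral subspace $\Delta\ge T^2$.

\subsection{The result}
We allow the eigenvalues and the test function to vary slowly with the frequency.

\begin{theorem}\label{main}
For every $\theta>0$ there are $c>0$ and $T_0$ such that the following holds for $T\ge T_0$. Let $\phi\in V_{T^c}$ be a unit vector of frequency at least $T$. Let $\psi$ be a function on $X$ with $|\psi|\le1$ and Lipschitz constant at most $T^c$. Then
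\[
\Bigl|\int_X\psi|\phi|^2dx-\int_X\psi\,dx\Bigr|\le\theta .
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $V\subset L^2(X)$ be an infinite-dimensional sum of finitely many irreducible subrepresentations, and let $\Pi$ be the orthogonal projection to $V$.
\begin{enumerate}
\item If unit vectors $\phi_n\in V$ tend weakly to zero, then $|\phi_n|^2dx\to dx$. Equivalently, $\Pi\psi\Pi-(\int\psi)\Pi$ is compact for every $\psi\in C(X)$.
\item For every nonempty open $\Omega\subset X$ there is a constant $C$ such that $\|\phi\|_{L^2(X)}\le C\|\phi\|_{L^2(\Omega)}$ for all $\phi\in V$.
\item Fix an integer $k>d/2$ and put
\[
Q_T(\phi)=\|\phi\|^2+T^{-2k}\sum\|Y_{j_1}\cdots Y_{j_k}\phi\|^2,\qquad
N_T(x)=\sup_{0\ne\phi\in V^\infty}\frac{|\phi(x)|^2}{Q_T(\phi)} .
\]
Then $N_T(x)\sim\operatorname{tr}_V(Q_T^{-1})$ as $T\to\infty$, uniformly in $x$.
\end{enumerate}
\end{corollary}

\begin{remarks}
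1. A vector of $K$-type $\tau$ has frequency $\gg|\tau|$. So vectors of $K$-type $\tau\to\infty$ equidistribute, even if the representation varies, provided its infinitesimal character has size $|\tau|^{o(1)}$.

2. The trace in (3) depends only on the isomorphism class of $V$. Bernstein and Reznikov \cite{BR} showed that such a relative trace determines the Sobolev norm of the evaluation functional up to constants. Statement (3) makes this an asymptotic formula.

3. Our proof gives no useful rate, whereas a power saving is known for $\operatorname{PSL}_2(\br)$. It also says nothing about the range $\Lambda\asymp T$, which is that of the Rudnick--Sarnak conjecture.
\end{remarks}

\subsection{Examples}
Irreducibility of $\Gamma$ is necessary. On a product $X_1\times X_2$ one can take $\phi_n\otimes\phi$ with $\phi$ fixed.

The real difficulty comes from closed orbits of semisimple subgroups. They carry measures invariant under unipotent flows, so a classification of invariant measures does not exclude them. Nor can one simply pass to the limit from regular elements. In $\mathfrak{sl}_4$, the centralizer of $tE_{12}+E_{23}+tE_{34}$ tends, as $t\to0$, to the span of $E_{23}$, $E_{13}+E_{24}$ and $E_{14}$. This span lies in a copy of $\mathfrak{sp}_4$.

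\subsection{Idea of the proof of Theorem \ref{main}}
We cut $\phi$ into pieces localized near points $TE$ with $E$ nilpotent. The diagonal subgroup of an $\mathfrak{sl}_2$-triple through $E$ lowers the frequency of such a piece. Cutting and translating repeatedly gives a Markov chain of vectors, which we call the descent. Along the descent the nearby nilpotent orbit can only jump to a larger one.

The density of each piece is almost invariant under a one-parameter unipotent group. A convexity argument then shows that a step of the descent essentially cannot decrease the entropy deficit at a given scale. There are at most $d$ jumps, so there is a long range of frequencies in which a jump is unlikely. We show that this forces the density to vary slowly along the \emph{whole} centralizer of $E$. In that range, each step bounds the deficit at one scale by the deficit at a strictly coarser scale, where it is eventually small for trivial reasons. So the original density has almost full dimension, and the spectral gap completes the proof.

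Several ingredients are borrowed. Localized vectors are used as in \cite{NV}. The descent resembles the one in the $p$-adic homogeneity theorems of Waldspurger and DeBacker \cite{D}. Submodularity inequalities for skewed boxes were used in homogeneous dynamics by B\'enard--He \cite{BH}; see also \cite{BHZ,L}. Averaging entropy over scales is as in \cite{HS}, and the end of Lemma \ref{concave} is the midpoint argument of discrete convex analysis \cite{M}. The passage from large dimension to equidistribution goes back to Venkatesh \cite{V}.

\section{Representation theory}

\subsection{Conventions}
We fix a small $\theta>0$ and prove Theorem \ref{main} with $O(\theta)$ on the right. Put
\[
\eps=\theta^2,\qquad J=\lceil d\theta^{-2}\rceil,\qquad l=\theta^{-2J-1},\qquad L=e^l .
\]
Constants in $O$, $\ll$ and $\asymp$ depend only on $X$, unless they carry the subscript $\theta$. In particular they do not depend on $L$. All frequencies are assumed to be large in terms of $\theta$.

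\subsection{Localized vectors}
A smooth unit vector $\phi$ is \emph{localized at $\xi\in\fg$ with width $\omega$} if
\[
\|(Z_1-i\la\xi,Z_1\ra)\cdots(Z_n-i\la\xi,Z_n\ra)\phi\|\le\omega^n
\]
for all $n\le\max d_j$ and all unit vectors $Z_1,\dots,Z_n\in\fg$. In that case $R(g)\phi$ is localized at $\Ad(g)\xi$ with width $\|\Ad g^{-1}\|\omega$.

\begin{lemma}\label{loc}
Let $\Lambda\le T^{1/4}$ and $|\zeta|\le1/\theta$. If $\phi\in V_\Lambda$ is localized at $T\zeta$ with width $T^{2/3}$, then
\[
P_j(\zeta)\ll_\theta T^{-1/3},\qquad
\int_X(\zeta\psi)|\phi|^2dx\ll_\theta T^{-1/3}\|\psi\|_{C^2}.
\]
\end{lemma}

\begin{proof}
Localization gives $C_j\phi=(iT)^{d_j}P_j(\zeta)\phi+O_\theta(T^{d_j-1/3})$, while $\|C_j\phi\|\le\Lambda^{d_j}$. This proves the first bound. Write $C_1=\sum Y_jY^j$, where $Y^j$ is the dual basis. Then
\[
2\sum_j\bigl((Y_j\psi)Y^j\phi,\phi\bigr)
=(\psi\phi,C_1\phi)-(\psi C_1\phi,\phi)-((C_1\psi)\phi,\phi)\ll\Lambda^2\|\psi\|_{C^2}.
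\]
Substitute $Y^j\phi=iT\la\zeta,Y^j\ra\phi+O(T^{2/3})$ and divide by $T$.
\end{proof}

\subsection{Cutting}
For a window $b\in C_c^\infty(\fg)$, define the windowed Fourier transform
\[
\CF_b\phi(\xi,x)=(2\pi)^{-d/2}\int_\fg b(Y)e^{-i\la\xi,Y\ra}\phi(x\exp Y)\,dY .
\]
By the Plancherel formula,
\begin{equation}\label{planch}
\int_\fg|\CF_b\phi(\xi,x)|^2d\xi=\int_\fg|b(Y)|^2|\phi(x\exp Y)|^2dY .
\end{equation}
Hence $\CF_b:L^2(X)\to L^2(\fg\times X)$ has norm $\|b\|_2$.

Fix $\beta\in C_c^\infty(\fg)$ with $\|\beta\|_2=1$. Put $\beta_T(Y)=T^{d/4}\beta(T^{1/2}Y)$ and $\CF=\CF_{\beta_T}$. This is an isometry. To \emph{cut} a unit vector $\phi$ \emph{at frequency $T$} means to choose $\xi$ at random with density $\|\CF\phi(\xi,\cdot)\|^2$, and to pass to the unit vector $\hat\phi$ obtained by normalizing $\CF\phi(\xi,\cdot)$. It is smooth, and it lies in $V_\Lambda$ if $\phi$ does.

\begin{lemma}\label{cut}
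Let $\phi$ be a smooth unit vector, cut at frequency $T$.
\begin{enumerate}
\item $\int\psi\,(\EE|\hat\phi|^2-|\phi|^2)\,dx\ll T^{-1/2}\|\psi\|_{C^1}$.
\item The probability that $|\xi|\le T/\theta$, but $\hat\phi$ is not localized at $\xi$ with width $T^{1/2+\eps}$, is $O_\theta(T^{-2\eps})$.
\item If $\phi$ is localized at $\xi_0$ with width $\omega\ge T^{1/2}$, and $|\xi_0|\le T/\theta$, then $\EE|\xi-\xi_0|^2\ll_\theta\omega^2$.
\item If $\phi$ lies in the spectral subspace $T^2\le\Delta\le16T^2$, then $\theta T\le|\xi|\le T/\theta$ with probability $1-O(\theta^2)$.
\item Let $Z\in\fg$, and suppose $|[\xi,Z]|\le A$ for all $\xi$ in a measurable set $\Xi$. Then
\[
\bigl\|1_\Xi\bigl(\CF R(\exp Z)-R(\exp Z)\CF\bigr)\bigr\|\ll|Z|+AT^{-1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) follows from \eqref{planch}.

Near $0$ we have $\exp(tZ)\exp Y=\exp(Y+tZ^*(Y)+O(t^2))$, where $Z^*$ is an analytic vector field with $Z^*(0)=Z$. Integration by parts gives
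\[
(Z-i\la\xi,Z\ra)\CF_b\phi=\CF_{b_0}\phi+\sum_j\la\xi,Y_j\ra\CF_{b_j}\phi ,
\]
where $b_0=-\operatorname{div}(bZ^*)$ and $b_j$ is $ib$ times the $j$th coordinate of $Z^*-Z$. Call $b$ standard if it equals $T^{d/4}\tilde b(T^{1/2}Y)$ with $\tilde b$ in a bounded subset of $C_c^\infty(\fg)$. If $b$ is standard and $|Z|=1$, then $T^{-1/2}b_0$ and $T^{1/2}b_j$ are standard. So a product of $n$ such operators, applied to $\CF\phi$, has norm $O_\theta(T^{n/2})$ over $|\xi|\le T/\theta$. Chebyshev's inequality, for the finitely many products of basis vectors, gives (2).

The derivative of $\phi(x\exp Y)$ with respect to $Y$ in a unit direction $Z$ is $((Z+O(|Y|))\phi)(x\exp Y)$. Integration by parts now gives
\begin{equation}\label{parts}
\|i\la\xi,Z\ra\CF\phi-\CF(Z\phi)\|\ll T^{1/2}\|\phi\|+T^{-1/2}\|\nabla\phi\|
\end{equation}
for every smooth $\phi$. This implies (3), and also the bound $\EE|\xi|^2\ll T^2$ in the situation of (4). For the lower bound in (4), write $\phi=-\sum Y_j\phi_j$ with $\phi_j=Y_j\Delta^{-1}\phi$. We have $\|\phi_j\|\le1/T$, and $\|\nabla\phi_j\|\ll1$ by ellipticity. Applying \eqref{parts} to each $\phi_j$, we find that $\CF\phi$ has norm $O(\theta+T^{-1/2})$ over $|\xi|\le\theta T$.

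Finally, use $\exp Y\exp tZ=\exp tZ\exp(e^{-t\ad Z}Y)$, change variables and differentiate at $t=0$. With $y_j$ the coordinates of $Y$, we obtain
\[
\CF Z-Z\CF=\CF_{\partial_{[Z,Y]}\beta_T}-i\sum_j\la[\xi,Z],Y_j\ra\CF_{y_j\beta_T}.
\]
Over $\Xi$ this operator has norm $O(|Z|+AT^{-1/2})$. Duhamel's formula gives (5).
\end{proof}

\subsection{Slodowy slices}\label{slices}
We use the standard facts on nilpotent orbits in \cite{CM}. There are finitely many of them, and each is stable under positive scalars. In every nonzero orbit we fix an element $E$ and an $\mathfrak{sl}_2$-triple $(E,H,F)$, chosen so that $\vartheta H=-H$. Let $\fg_E$ and $\fg_F$ be the centralizers, and put $\fm=[\fg,F]$ and $a=\exp(-lH/2)$. Then $\fg=\fm\oplus\fg_E$, and
\[
\Ad(a)E=E/L,\qquad |\Ad(a)Z|\le|Z|\ \ (Z\in\fg_E),\qquad |\Ad(a)s|\ge|s|\ \ (s\in\fg_F).
\]
The map $(Y,s)\mapsto\Ad(\exp Y)(E+s)$ from $\fm\times\fg_F$ to $\fg$ is a chart near $0$.

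Suppose $s\in\fg_F$ is small and nonzero, and $E+s$ is nilpotent. Then the orbit of $E+s$ has larger dimension than that of $E$. Indeed, $[\fg,E+s]+\fg_F=\fg$. The sum is not direct, because the curve $e^{2t}\Ad(\exp(-tH))(E+s)$ lies in the orbit and has a nonzero tangent vector in $\fg_F$.

We fix $\eta\in(0,1)$, depending on $\theta$, so small that the ball $|s|\le3L^d\eta$ lies well inside each chart, and that
\begin{equation}\label{eta}
\|\Ad\bigl(\exp(-LE)\exp(L(E+s))\bigr)-1\|\le\tfrac12\qquad(|s|\le\eta).
\end{equation}

Compactness gives the following \emph{normalization}. If $\mathcal K\subset\CN\setminus\{0\}$ is compact, then every point close enough to $\mathcal K$ is moved, by an element of a fixed compact subset of $G$, to a point $E+s$ with $s\in\fg_F$ and $|s|\le\eta$. Here $E$ represents an orbit that meets $\mathcal K$. We make these choices measurably.

\subsection{The descent}
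A \emph{state of type $E$ at frequency $T$} is a pair $(\phi,s)$, where $s\in\fg_F$, $|s|\le\eta$, and $\phi\in V_\Lambda$ is localized at $T(E+s)$ with width $T^{1/2+2\eps}$. We define a random step from frequency $T$ to $T'=T/L$. It will only be used when $\Lambda\le T'^{1/4}$.

Put $\phi'=R(a)\phi$ and $s'=L\Ad(a)s$. Then $L|s|\le|s'|\le L^d|s|$, and $\phi'$ is localized at $T'(E+s')$ with width $O_\theta(T^{1/2+2\eps})$. Cut $\phi'$ at frequency $T'$. Call the outcome $(\xi,\hat\phi)$ \emph{good} if $|\xi-T'(E+s')|\le T'^{1/2+3\eps}$ and $\hat\phi$ is localized at $\xi$ with width $T'^{1/2+\eps}$. Otherwise the descent \emph{dies}. By Lemma \ref{cut}(2),(3), this has probability $O_\theta(T^{-2\eps})$.

For a good outcome, write in the chart
\begin{equation}\label{chart}
\xi/T'=\Ad(\exp Y)(E+s''),\qquad |Y|+|s''-s'|\ll T'^{-1/2+3\eps}.
\end{equation}
If $|s''|\le\eta$, the next state is $(R(\exp(-Y))\hat\phi,s'')$, again of type $E$.

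Suppose instead that $|s''|>\eta$. By Lemma \ref{loc}, all $P_j(E+s'')$ are $o(1)$ as $T\to\infty$. Hence $E+s''$ is within $o(1)$ of the compact set of nilpotent $E+z$ with $z\in\fg_F$ and $\eta\le|z|\le2L^d\eta$. The normalization turns $\hat\phi$ into a state whose type has an orbit of larger dimension. We call this a \emph{jump}. A trajectory has at most $d$ jumps.

The next proposition says that a vector which is unlikely to jump for a long time is almost invariant under small elements of the centralizer.

\begin{proposition}\label{smooth}
Let $S$ be large, with $\Lambda\le(S/L)^{1/4}$. Let $(\phi,s)$ be a state of type $E$ at frequency $T>S$. Let $p$ be the probability that the descent from this state jumps or dies at a step starting from a frequency greater than $S$. Then for $Z\in\fg_E$ with $|Z|\le1$,
\[
\|R(\exp Z)\phi-\phi\|^2\le4p+O_\theta\bigl(|Z|(T^{7\eps}+S^3)+S^{-\eps}\bigr).
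\]
\end{proposition}

\begin{proof}
Denote the left side by $q(\phi,Z)$. If $T<S^3$, then $q\le2\|Z\phi\|\ll|Z|S^3$. So let $T\ge S^3$.

Suppose first that $|s|>T^{-1/2+4\eps}$. By \eqref{chart}, a good step without a jump gives $|s''|\ge L^{3/4}|s|$. The new state therefore satisfies the same inequality at frequency $T'$. After $n$ such steps we have $1>\eta\ge L^{3n/4}T^{-1/2}$, so the frequency is still greater than $T^{1/3}\ge S$. Hence $p=1$, and there is nothing to prove.

Now let $|s|\le T^{-1/2+4\eps}$, and put $Z'=\Ad(a)Z\in\fg_E$. We claim that
\begin{equation}\label{rec}
q(\phi,Z)\le\EE\,q(\phi_1,Z')+O_\theta(|Z|T^{7\eps}+T^{-\eps}).
\end{equation}
Here $\phi_1$ is the next vector of the descent, and $q(\phi_1,Z')$ is read as $4$ after a jump or death. Since $|Z'|\le|Z|$, we may iterate \eqref{rec} until one of the first two cases occurs. The errors form geometric progressions, and the proposition follows.

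The set $\Xi$ of good outcomes satisfies $|\xi-T'E|\ll_\theta T^{1/2+4\eps}$. As $[E,Z']=0$, we have $|[\xi,Z']|\ll_\theta|Z|T^{1/2+4\eps}$ on $\Xi$. Apply the isometry $\CF$, use Lemma \ref{cut}(5) on $\Xi$, and use Cauchy--Schwarz on its complement. This gives
\begin{align*}
(R(\exp Z)\phi,\phi)&=(R(\exp Z')\phi',\phi')\\
&=\EE\bigl[1_\Xi\,(R(\exp Z')\hat\phi,\hat\phi)\bigr]+O_\theta(|Z|T^{4\eps}+T^{-\eps}).
\end{align*}
If there is no jump, then $q(\phi_1,Z')=q(\hat\phi,Z'')$ with $Z''=\Ad(\exp Y)Z'$. By Duhamel's formula,
\[
\|R(\exp Z'')\hat\phi-R(\exp Z')\hat\phi\|\le\sup_{0\le t\le1}\|U_t\hat\phi\|,
\qquad U_t=e^{-t\ad Z'}(Z''-Z').
\]
We have $|U_t|\ll|Y||Z|$. Moreover $\la E,U_t\ra=\la E,Z''-Z'\ra\ll|Y|^2|Z|$, because $\la E,[Y,Z']\ra=0$. Therefore
\[
\|U_t\hat\phi\|\le T'|\la E,U_t\ra|+\bigl(|\xi-T'E|+T'^{1/2+\eps}\bigr)|U_t|\ll_\theta|Z|T^{7\eps}.
\]
Since $q(\phi,Z)=2-2\operatorname{Re}(R(\exp Z)\phi,\phi)$, this proves \eqref{rec}.
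\end{proof}

\section{Entropy}

\subsection{The deficit}
Let $\CB$ be the unit ball of $\fg$, and let $\mathsf Y$ be a random vector with a fixed smooth density supported in $\CB$. Let $x\in X$ be a random point with density $m$. For $A\in\operatorname{GL}(\fg)$ put $x_A=x\exp(A\mathsf Y)$, always with a fresh independent copy of $\mathsf Y$. Let $m_A$ be the density of $x_A$. The \emph{deficit} of $m$ for the shape $A$ is
\[
D(m,A)=\int_Xm_A\log m_A\,dx\ge0 .
\]
It is convex in $m$, and affine up to an error $\log2$ on mixtures of two densities. Also,
\begin{equation}\label{equiv}
D(R(g)m,\Ad(g)A)=D(m,A).
\end{equation}

All shapes below have the form $A=\rho A_0$, where $\|A_0^{\pm1}\|\le L^{O(1)}$ and $\rho$ is small in terms of $\theta$. Shapes that we compare have the same $\rho$. On the boxes $A\CB$ the group law is then addition, up to an error $O_\theta(\rho^2)$ which is smaller than each box. We put $v(A)=\log|\det A|$, so that $D(m,A)\le-v(A)+O(1)$. For two boxes, $\asymp$ means that each lies in a bounded multiple of the other.

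\begin{lemma}\label{ent}
\leavevmode
\begin{enumerate}
\item If $A\CB\subset O(1)A'\CB$, then
\[
-O(1)\le D(m,A)-D(m,A')\le v(A')-v(A)+O(1).
\]
In particular, any two shapes give deficits differing by $O(l)$.
\item If $A_\cap\CB\asymp A\CB\cap A'\CB$ and $A_+\CB\asymp A\CB+A'\CB$, then
\[
D(m,A)+D(m,A')\le D(m,A_\cap)+D(m,A_+)+O(1).
\]
\item If $|\int\psi\,(m-m')\,dx|\le\rho^{d+3}\|\psi\|_{C^2}$ for all $\psi$, then $|D(m,A)-D(m',A)|\le1$.
\item Let $\fz\subset\fg$ be a subspace. Suppose $\|R(\exp Z)m-m\|_1\le\delta$ for all $Z\in\fz$ with $|Z|\le\rho^{2/3}$. If $A\CB+\fz=A'\CB+\fz$, then $D(m,A)-D(m,A')\ll1+\delta l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be differential entropy with respect to $dx$, and let $I$ be mutual information. Then $h(x_A)=-D(m,A)$ and $I(x;x_A)=h(x_A)-v(A)+O(1)$.

Suppose a random variable $z$ determines $x$ up to a factor in $\exp(O(1)A\CB)$. Then $h(x_A|z)\le v(A)+O(1)$, so data processing gives
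\begin{equation}\label{star}
I(x;z)\ge I(x_A;z)\ge I(x;x_A)-O(1).
\end{equation}
Next suppose $y\in x\exp(O(1)A\CB)$ almost surely. We have $h(y_A)=I(x;y_A)+h(y_A|x)$ and $h(y_A|x)\ge v(A)-O(1)$. By \eqref{star} and symmetry,
\begin{equation}\label{starstar}
h(y_A)=h(x_A)+O(1).
\end{equation}

(1) By \eqref{star}, $I(x;x_A)\ge I(x;x_{A'})-O(1)$. This is the upper bound. By \eqref{starstar} and Jensen's inequality, $h(x_{A'})+O(1)=h((x_A)_{A'})\ge h(x_A)$. This is the lower bound. For the last assertion, compare both shapes with a ball containing them.

(2) Since $x_A$ and $x_{A'}$ are independent given $x$,
\[
I(x;x_A)+I(x;x_{A'})=I(x;x_A,x_{A'})+I(x_A;x_{A'}).
\]
The first term on the right is at least $I(x;x_{A_\cap})-O(1)$ by \eqref{star}. By \eqref{starstar}, the second is at least
\[
I((x_A)_{A_+};x_{A'})\ge h((x_A)_{A_+})-v(A_+)-O(1)=I(x;x_{A_+})-O(1).
\]
Finally $v(A)+v(A')=v(A_\cap)+v(A_+)+O(1)$, since two ellipsoids can be diagonalized simultaneously.

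(3) The smoothing kernel has $C^2$-norm $O_\theta(\rho^{-d-2})$. So $\|m_A-m'_A\|_\infty\ll_\theta\rho$, while both densities are $O_\theta(\rho^{-d})$. The deficits differ by $O_\theta(\rho\log(1/\rho))$.

(4) Let $\fz_0$ be the ball of radius $\|A\|+\|A'\|$ in $\fz$. Choose a shape with $A''\CB\asymp A\CB+\fz_0\asymp A'\CB+\fz_0$. By symmetry it suffices to bound $\Phi(m)=D(m,A)-D(m,A'')$.

Let $\mathsf Z$ be uniform in $\fz_0$, and let $m^*$ be the density of $y=x\exp\mathsf Z$. Given $x$, the point $y_A$ has density $O(e^{-v(A'')})$. So \eqref{star} and \eqref{starstar} give
\[
h(y_A)\ge I(x;x_{A''})+v(A'')-O(1)=h(y_{A''})-O(1).
\]
Together with (1), this shows $\Phi(m^*)=O(1)$. Since $\|m-m^*\|_1\le\delta$, we can write $m=(1-t)m_0+tm_1$ and $m^*=(1-t)m_0+tm_2$ with probability densities $m_i$ and $t\le\delta$. The functional $\Phi$ is always $O(l)$, and it is affine up to $O(1)$ on these mixtures. Hence $\Phi(m)\ll1+\delta l$.
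\end{proof}

\subsection{Averaging over scales}
Let $\sigma$ and $w$ be large in terms of $\theta$. For $\|A^{\pm1}\|\le L^{O(1)}$ put
\[
\bar D_\sigma(m,A)=\frac1w\int_\sigma^{\sigma+w}D(m,e^{-t}A)\,dt,\qquad \bar D_\sigma(m)=\bar D_\sigma(m,1).
\]
In $\SL_2(\br)$ let $\alpha=\operatorname{diag}(L^{-1/2},L^{1/2})$ and $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

\begin{lemma}\label{concave}
Let $\varrho$ be one of finitely many fixed representations of $\SL_2(\br)$ on the vector space $\fg$. Then for every density $m$,
\[
\bar D_\sigma(m,\varrho(\alpha))+\bar D_\sigma(m,\varrho(u\alpha))\le2\bar D_\sigma(m)+O(1).
\]
\end{lemma}

\begin{proof}
Put $\bar u_t=\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$ and $w_0=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then
\[
\alpha=\bar u_1\,\alpha\,\bar u_{-1/L},\qquad u\alpha=\bar u_1\,\alpha^{-1}w_0\,\bar u_{1/L}.
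\]
Choose a weight basis for $\varrho$. For bounded $n\in\mathbb Z^d$ put $A_n=\varrho(\bar u_1)\operatorname{diag}(L^{n_i/2})$ and $f(n)=\bar D_\sigma(m,A_n)-\bar D_\sigma(m)$. If $n$ is the vector of weights, then $\varrho(\alpha)\CB\asymp A_{-n}\CB$ and $\varrho(u\alpha)\CB\asymp A_n\CB$. So it suffices to show that $f(n)+f(-n)\le O(1)$.

Let $\mathbf 1=(1,\dots,1)$. Up to errors $O(1)$ we have
\[
f(0)=0,\quad f(n)+f(n')\le f(\min(n,n'))+f(\max(n,n')),\quad f(n+\mathbf 1)=f(n)+f(\mathbf 1).
\]
The first two relations follow from Lemma \ref{ent}(1),(2). For the third, note that
\[
f(n+\mathbf 1)-f(n)=\frac1w\int_0^{l/2}\bigl(D(m,e^{t-\sigma}A_n)-D(m,e^{t-\sigma-w}A_n)\bigr)dt .
\]
By Lemma \ref{ent}(1), this is independent of $n$ up to $O(l^2/w)=O(1)$.

Now put $k=\max_in_i+\min_in_i$ and $n^*=\max(n,k\mathbf 1-n)$. Apply the second relation to $n$ and $k\mathbf 1-n$, and then the third. We obtain
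\[
f(n)+f(-n)\le f(n^*)+f(-n^*)+O(1).
\]
The range of the entries of $n^*$ is at most half that of $n$. After boundedly many repetitions we reach a multiple of $\mathbf 1$, for which the sum is $O(1)$.
\end{proof}

We can now compare deficits before and after a translation. Put $c_1=1/(4d+12)$.

\begin{proposition}\label{step}
Let $(\phi,s)$ be a state of type $E$ at frequency $T\ge\Lambda^4$, and suppose $\sigma+w\le c_1\log T$. Put $m=|\phi|^2$ and $m'=R(a)m$.
\begin{enumerate}
\item We have $\bar D_\sigma(m)\le\bar D_\sigma(m')+O(1)$.
\item If $\|R(\exp Z)\phi-\phi\|\le\delta$ for all $Z\in\fg_E$ with $|Z|\le e^{-\sigma/2}$, then
\[
\bar D_\sigma(m)\le\bar D_{\sigma-l/2}(m')+O(1+\delta l).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g=\exp(L(E+s))$. Integrating the second bound of Lemma \ref{loc} along the flow gives $\int\psi\,(R(g)m-m)\,dx\ll_\theta T^{-1/3}\|\psi\|_{C^2}$. All scales involved satisfy $\rho^{d+3}\ge T^{-1/4}$. By \eqref{equiv}, Lemma \ref{ent}(1),(3) and \eqref{eta},
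\[
\bar D_\sigma(m)=\bar D_\sigma(R(g)m,\Ad g)=\bar D_\sigma(m,\Ad\exp(LE))+O(1).
\]
Since $a\exp(LE)=\exp(E)a$, another use of \eqref{equiv} yields
\begin{equation}\label{two}
2\bar D_\sigma(m)=\bar D_\sigma(m',\Ad a)+\bar D_\sigma(m',\Ad(\exp(E)a))+O(1).
\end{equation}
Lemma \ref{concave}, for the adjoint action of the triple, gives (1).

For (2) we use a different action. Consider an irreducible summand of $\fg$ under the triple, with weights $-n,\dots,n$. Its image in $\fg/\fg_E$ has weights $-n,\dots,n-2$, and $\ad E$ acts there by a single Jordan block. Hence $\ad E$ and $\ad H+1$ extend to an $\mathfrak{sl}_2$-triple of operators on $\fg/\fg_E\simeq\fm$. Let $\varrho$ be the resulting representation of $\SL_2(\br)$ on $\fm\oplus\fg_E$, trivial on $\fg_E$. On the quotient $\fg/\fg_E$ we have
\[
\Ad a=L^{1/2}\varrho(\alpha),\qquad \Ad(\exp(E)a)=L^{1/2}\varrho(u\alpha).
\]
By hypothesis, $\|R(\exp Z)m'-m'\|_1\le2\delta$ for $Z\in\fg_E$ with $|Z|\le L^{-d}e^{-\sigma/2}$. So Lemma \ref{ent}(4) lets us make these two replacements in \eqref{two}, at a cost of $O(1+\delta l)$. The factor $L^{1/2}$ changes $\sigma$ to $\sigma-l/2$. Now apply Lemma \ref{concave}.
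\end{proof}

\begin{proposition}\label{full}
Put $c_2=c_1\theta^{2J}/4$. Let $\Lambda\le T^{c_2}$ and $\theta\le|\zeta|\le1/\theta$. Let $\phi\in V_\Lambda$ be localized at $T\zeta$ with width $T^{1/2+\eps}$. Then there is $\rho\in[T^{-c_1},T^{-c_2}]$ such that
\[
D(|\phi|^2,\rho)\ll\theta\log(1/\rho).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{loc}, $\zeta$ is close to $\CN$. The normalization of \ref{slices} turns $\phi$ into a state, and changes the deficits by $O_\theta(1)$. Put $\tau=\log T$ and $T_k=TL^{-k}$. Run the descent as long as $\log T_k>\theta^{2J}\tau$. It dies with probability $o(1)$. Let $m_k$ be the density of its $k$th vector. We take all deficits to be $0$ after death.

Consider the $J$ disjoint intervals $(\theta^{2j+2}\tau,\theta^{2j}\tau]$, $0\le j<J$. There are at most $d$ jumps. So for one of these intervals, say $(\theta^2\tau_1,\tau_1]$, the probability of a jump at a step with $\log T_k$ in the interval is at most $\theta^2$. Put
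\[
S=e^{\theta^2\tau_1},\qquad \sigma=c_1\tau_1/4,\qquad w=\theta\sigma .
\]
Let $k_1$ be the first index with $\log T_{k_1}\le\tau_1$, and let $k_2=k_1+\lfloor2(1-\theta)\sigma/l\rfloor$. Define $\sigma_k=\sigma$ for $k\le k_1$, and $\sigma_k=\sigma-(k-k_1)l/2$ for $k_1\le k\le k_2$. For all $k\le k_2$ we have $\sigma_k\ge\theta\sigma$ and $\log T_k\ge2\tau_1/3$. Hence $\sigma_k+w\le c_1\log T_k$.

For $k_1\le k<k_2$, apply Proposition \ref{smooth} to the $k$th state, with $|Z|\le e^{-\theta\sigma/2}=e^{-c_1\theta\tau_1/8}$. Since $T_k^{7\eps}+S^3\le2e^{7\theta^2\tau_1}$ and $\theta$ is small, the error term is $o(1)$. The expectation of $p$ is at most $\theta^2+o(1)$. So the hypothesis of Proposition \ref{step}(2) holds at scale $\sigma_k$ with a random $\delta_k$ satisfying $\EE\delta_k\le3\theta$. For $k<k_1$ we use Proposition \ref{step}(1) and put $\delta_k=0$.

The translation is followed by a cut. By Lemmas \ref{cut}(1) and \ref{ent}(3) and convexity, the deficit before the cut exceeds the expected deficit after it by at most $1$. Bad outcomes contribute $O_\theta(T_k^{-2\eps}\log T_k)=O(1)$. Passing from $\hat\phi$ to the next state changes the deficit by $O(1)$ without a jump, and by $O_\theta(1)$ with one. Thus
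\[
\EE\bar D_{\sigma_k}(m_k)\le\EE\bar D_{\sigma_{k+1}}(m_{k+1})+O(1+l\,\EE\delta_k)+O_\theta\bigl(\mathbb P(\text{jump at step }k)\bigr).
\]
Sum this over $k<k_2$. We have $k_2\le\tau/l$ and $(k_2-k_1)l\le2\sigma$. At the last index we use the trivial bound $\bar D_{\sigma_{k_2}}\ll\sigma_{k_2}+w\ll\theta\sigma$. The result is
\[
\bar D_\sigma(|\phi|^2)\ll\theta\sigma+\tau/l+O_\theta(1)\ll\theta\sigma ,
\]
since $\tau/l=\theta^{2J+1}\tau\le\theta\tau_1$. Take $\rho=e^{-t}$ for a suitable $t\in[\sigma,\sigma+w]$.
\end{proof}

\section{Equidistribution}

\subsection{Spectral gap}
The action of $G$ on the functions of mean zero on $X$ has a strong spectral gap; see \cite{KS} and the references there. By the standard bounds for matrix coefficients of smooth vectors \cite{CHH,KSp}, there are therefore $\kappa_1>0$ and $k_0\ge2$ such that
\begin{equation}\label{mix}
(R(g)\psi,\psi)\ll\|\Ad g\|^{-\kappa_1}\|\psi\|_{C^{k_0}}^2
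\end{equation}
for every smooth $\psi$ of mean zero. This is our only use of the irreducibility of $\Gamma$.

\subsection{Proof of Theorem \ref{main}}
We may assume that $\psi$ is real and has mean zero. After smoothing at scale $T^{-2c}$, which changes $\psi$ by $O(T^{-c})$, we may also assume $\|\psi\|_{C^{k_0}}\ll T^{2k_0c}$. We take $c$ to be a sufficiently small multiple of $c_2$. We must show that $(\psi\phi,\phi)\ll\theta$.

\subsubsection{Localized vectors}
First let $\phi$, $\zeta$ and $\rho$ be as in Proposition \ref{full}, and put $m=|\phi|^2$. By Lemma \ref{loc} and the \L ojasiewicz inequality, there is a nilpotent $\zeta_0$ with $|\zeta-\zeta_0|\ll_\theta T^{-\kappa}$, where $\kappa\in(0,1/3]$ depends only on $G$. Put
\[
N=\rho^{-\kappa/(10d)},\qquad \psi_N=\frac1N\int_0^NR(\exp t\zeta_0)\psi\,dt .
\]
For $|t|\le N$ we have $\|\Ad\exp t\zeta_0\|\ll_\theta N^d$. So the second bound of Lemma \ref{loc} and the mean value theorem give, respectively,
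\[
\int(\psi-\psi_N)\,m\,dx\ll_\theta N^{2d+1}T^{-\kappa}\|\psi\|_{C^2},\qquad
\int\psi_N(m-m_\rho)\,dx\ll_\theta\rho N^d\|\psi\|_{C^1}.
\]
Both are $o(1)$.

The operator $t\ad\zeta_0$ is a fixed polynomial of degree less than $d$ in $\Ad\exp t\zeta_0$. Hence $\|\Ad\exp t\zeta_0\|\gg_\theta|t|^{1/d}$. By \eqref{mix}, $\|\psi_N\|^2\ll_\theta N^{-\kappa_2}\|\psi\|^2_{C^{k_0}}$ with $\kappa_2=\min(1/2,\kappa_1/d)$. So the set $\Omega=\{|\psi_N|>\theta\}$ has measure at most $N^{-\kappa_2/2}$. Jensen's inequality and Proposition \ref{full} give
\[
\int_\Omega m_\rho\,dx\le\frac{D(m,\rho)+\log2}{\log(1/|\Omega|)}\ll\theta .
\]
Therefore $\int\psi m\,dx\ll\theta$.

\subsubsection{General vectors}
Next let $\phi\in V_{T^c}$ be a unit vector in the spectral subspace $T^2\le\Delta\le16T^2$. Cut it at frequency $T$. By Lemma \ref{cut}(2),(4), the previous case applies to the outcome with probability $1-O(\theta^2)$. Lemma \ref{cut}(1) then gives $(\psi\phi,\phi)\ll\theta$. The same holds with $T$ replaced by $2^jT$, $j\ge0$.

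Let $\Pi_j$ be the projection to the part of $V_{T^c}$ where $4^jT^2\le\Delta<4^{j+1}T^2$. By polarization, $\|\Pi_k\psi\Pi_j\|\ll\theta$ for $|j-k|\le1$. For $k\ge j+2$, the operator $B=\Pi_k\psi\Pi_j$ satisfies
\[
\tfrac34\,4^kT^2\|B\|\le\|\Delta B-B\Delta\|=\|\Pi_k[\Delta,\psi]\Pi_j\|\ll2^jT\|\psi\|_{C^2}.
\]
These norms sum to $O(\|\psi\|_{C^2}/T)=o(1)$. Hence $\sum_{j,k}\Pi_k\psi\Pi_j$ has norm $O(\theta)$, which proves the theorem. \qed

\appendix
\section{Proof of Corollary \ref{cor}}

\subsection{Equidistribution}
The space $V$ lies in a fixed $V_\Lambda$. The projection to $\Delta<T^2$ has finite rank, so it sends a weakly null sequence to a sequence tending to $0$ in norm. Theorem \ref{main} now gives $(\psi\phi_n,\phi_n)\to\int\psi$ for Lipschitz $\psi$, and hence for continuous $\psi$. A self-adjoint operator is compact exactly when its quadratic form tends to $0$ along weakly null sequences. This proves (1).

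\subsection{Observability}
Choose a nonzero continuous $\psi$ with $0\le\psi\le1_\Omega$. By (1), the operator $\Pi\psi\Pi$ on $V$ is a positive scalar plus a compact operator. This has two consequences. First, the vectors of $V$ vanishing on a given nonempty open set form a finite-dimensional space. Second, (2) holds as soon as $\Pi\psi\Pi$ is injective on $V$.

Let $\phi$ lie in its kernel, so that $\phi$ vanishes on an open set. For a small neighbourhood $U$ of the identity, the vectors $R(U)\phi$ vanish on a common open set. They therefore span a finite-dimensional space $W_U$. As $U$ shrinks, these spaces stabilize to a space $W$. If $U'^2\subset U$, then $R(U')W_{U'}\subset W_U$, so $W$ is $G$-invariant. Finite-dimensional unitary representations of $G$ are trivial. Hence $\phi$ is constant, and so $\phi=0$.

\subsection{The evaluation functional}
Choose an orthonormal basis $\phi_j$ of $V$ which diagonalizes $Q_1$, and write $Q_T(\phi_j)=1+\mu_jT^{-2k}$. Then
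\[
N_T(x)=\sum_j\frac{|\phi_j(x)|^2}{1+\mu_jT^{-2k}},
\]
and this is bounded in $x$ by the Sobolev embedding theorem. Its integral is $\operatorname{tr}_V(Q_T^{-1})$, which tends to infinity. By (1), $N_T/\int N_T\to1$ weakly. On the other hand, $Q_T(R(g)\phi)\le\|\Ad g^{-1}\|^{2k}Q_T(\phi)$, so
\[
N_T(xg)\le\|\Ad g^{-1}\|^{2k}N_T(x).
\]
Thus the functions $\log N_T$ are equicontinuous, and the convergence is uniform. \qed

\end{document}
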